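# Serre's question on thin sets in projective space, in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a thin subset of $\mathbb P^n(K)$, where $K$ is a number field, has $O(B^n(\log B)^\gamma)$ points of height at most $B$. This answers a question of Serre. The bound was known for covers of degree at least 4 and was open in degrees 2 and 3. The proof is a recursive sieve that uses the invariance of the problem under scaling. It treats all degrees at once and needs no smoothness hypothesis.

## 1. Introduction

Let $K$ be a number field and let $H$ be the multiplicative Weil height relative to $K$, so that $\mathbb P^n(K)$ has $\asymp B^{n+1}$ points of height at most $B$. A subset of $\mathbb P^n(K)$ is *thin* if it lies in a finite union of sets of two types:

- the $K$-points of a proper closed subvariety;
- $f(V(K))$, where $V$ is an integral $K$-variety of dimension $n$ and $f:V\to\mathbb P^n$ is dominant of degree $\delta\ge2$.

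A set of the first type has $O(B^n)$ points of height at most $B$. For the second type put
$$N(f,B)=\#\{x\in f(V(K)):H(x)\le B\}.$$
Serre [Se, p. 178] asked whether $N(f,B)\ll_f B^n(\log B)^\gamma$ for some $\gamma$.

### Previous results

The large sieve gives $N(f,B)\ll B^{n+1/2}\log B$, by Cohen [C] and Serre [Se]. The case $n=1$ is settled in [Se, §9.7].

For $K=\mathbb Q$ and $n=2$, Broberg [Br] obtained $B^{2+\varepsilon}$ if $\delta\geq3$ and $B^{9/4+\varepsilon}$ if $\delta=2$. Ghosh, Kumar, Mallesham and Singh [GKMS] obtained $B^{21/10+\varepsilon}$ for del Pezzo surfaces of degree two. Heath-Brown and Pierce [HBP] reached Serre's exponent for smooth cyclic covers in at least ten variables. See [BPW] for a survey.

The best general result is due to Buggenhout, Cluckers, Salberger, Santens and Vermeulen [BCSSV]:
$$N(f,B)\ll_f\begin{cases}B^n&\delta\ge5,\\ B^n(\log B)^{O(1)}&\delta=4,\\ B^{n-1+2/\sqrt\delta}(\log B)^{O(1)}&\delta=2,3.\end{cases}$$
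Thus the known exponents were $n+0.414\ldots$ in degree 2 and $n+0.154\ldots$ in degree 3.

### New results

**Theorem 1.** *Let $K$ be a number field, $V$ an integral $K$-variety of dimension $n\geq1$, and $f:V\to\mathbb P^n$ a dominant morphism of degree $\delta\ge2$. There is $\gamma=\gamma(K,n,\delta)$ such that*
$$N(f,B)\ll_f B^n(\log B)^\gamma\qquad(B\ge2).$$
*In particular, Serre's question has a positive answer for every thin subset of $\mathbb P^n(K)$.*

The cases $\delta=2,3$ with $n\ge2$ are new. The logarithm cannot be omitted in general: for $n\ge2$ there are $\gg B^n\log B$ points of $\mathbb P^n(\mathbb Q)$ of height at most $B$ for which $x_0x_1$ is a square.

**Corollary 2.** *An integral variety $V\subset\mathbb P^N_K$ of dimension $n\geq1$ and degree $\delta\ge2$ has $O_V(B^n(\log B)^\gamma)$ rational points of height at most $B$.*

Indeed, a general linear projection $V\to\mathbb P^n$ has degree $\delta$, has finite fibres of bounded size, and increases heights by at most a constant factor. The corollary was known for $\delta\ge4$ [BCK, D]. For cubics the known bound was $B^{n+\varepsilon}$, by Salberger [Sa] and, uniformly in $V$, in a recent preprint of Huang and Liu [HL]. We remove the $\varepsilon$, but our constant depends on $V$.

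### The idea

There is a parallel with an observation of Dehennin [D]. The projective Schwartz–Zippel bound is proved by passing to the affine cone. This is wasteful, because the extremal affine example, a union of parallel hyperplanes, is not a cone. Dehennin does better by counting subspaces through the origin, each weighted by the reciprocal of its height.

The Cohen–Serre bound is also proved on the affine cone. Its extremal example, $\{x_0\text{ is a square}\}$, is again a union of parallel hyperplanes. We use scale invariance on the Fourier side. A scale-invariant function modulo a prime is a combination of hyperplanes through the origin. After Poisson summation, the frequencies for all moduli are therefore indexed by the same rational hyperplanes of small height. As a result, the dual of a second moment is again a second moment.

Hyperplanes over which the Galois closure of the cover is reducible are counted separately, weighted by reciprocal height as in [D]. On the remaining frequencies we delete one prime from the modulus and apply Poisson summation again. This bounds the second moment by a small multiple of itself plus an acceptable term.

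Recursion through Poisson summation goes back to Heath-Brown's quadratic large sieve [HB]; see also Young [Y] for rationals ordered by height. Factorable moduli were used for Serre's question in [HBP, GKMS].

## 2. Preliminaries

Let $\mathcal O$ be the ring of integers of $K$, $\mathfrak d$ the different, $\nu=[K:\mathbb Q]$, and $\mathrm N$ the absolute norm. Write $K_\infty=\prod_vK_v$, where $v$ runs over the $r$ infinite places, and let $|\cdot|_v$ be the usual absolute value. For $x\in K_\infty^m$ put
$$\|x\|=\max_{v,i}|x_i|_v^{\nu}.$$
Throughout, $\mathcal L=\log B$.

### Quoted results

**(F1) Boxes.** Let $\Lambda=\mathfrak a^m$ for a fixed fractional ideal $\mathfrak a$. For all $X>0$ there are $O(X^m)$ nonzero $x\in\Lambda$ with $\|x\|\le X$, and there are none if $X$ is small. For $X\ge1$, a fixed hypersurface contains $O(X^{m-1})$ of them.

**(F2) Representatives.** A point of $\mathbb P^{m-1}(K)$ of height $H$ has a representative $x\in\mathcal O^m$ with $\|x\|\ll H$. It has $O(X/H)$ representatives in $\Lambda$ with $\|x\|\le X$. Both facts follow from the finiteness of the class number and the unit theorem.

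Consequently, if a set has $O(H^b(\log 2H)^\gamma)$ points of height at most $H$, where $b\ge1$ and $\gamma\geq0$, then it has $O(X^b(\log 2X)^{\gamma+1})$ representatives with $\|x\|\le X$, for $X\geq1$.

**(F3) Curves** [Se, §9.7]. Let $C$ be a geometrically integral projective curve and $g:C\to\mathbb P^N$ a morphism with $\deg g^*\mathcal O(1)\ge2$. Then $O(B)$ points $x\in C(K)$ satisfy $H(g(x))\le B$.

**(F4) Bertini** [PoS, Theorem 1.5]. Let $Y$ be geometrically irreducible and let $Y\to\mathbb P^n$ be dominant and quasi-finite. The hyperplanes whose preimage is not geometrically irreducible form a constructible set of dimension at most 1.

**(F5) Chebotarev in families.** Let $\mathcal S$ be of finite type over $\mathbb Z$. Let $\mathcal Y\to\mathcal U$ be a finite étale $\Gamma$-torsor of smooth $\mathcal S$-schemes of finite type. The set of $s$ for which $\mathcal Y_s$ is geometrically irreducible is constructible [EGA, 9.7.7]. Suppose $s\in\mathcal S(\mathbb F_q)$ is such a point and $\dim\mathcal Y_s=b$. For a conjugation-stable subset $\Omega\subset\Gamma$, the number of points of $\mathcal U_s(\mathbb F_q)$ with Frobenius in $\Omega$ is
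$$\frac{\#\Omega}{\#\Gamma}\,q^b+O(q^{b-1/2}),$$
uniformly in $s$ and $q$. This is the Lang–Weil estimate for the twists of $\mathcal Y_s$; see also [KS, §9.7].

**(F6) Hilbert irreducibility** [PaS, Theorem 1.1]. Let $F\in K[u,z]$ be irreducible, of positive degree in each variable. The number of $u\in\mathcal O$ with $\|u\|\le B$ for which $F(u,z)$ is reducible in $K[z]$ is $\ll_{K,\deg F}(1+\log H(F))^6B^{1/2}$.

### Homogeneous functions

For each principal prime ideal fix a generator $p$ with $|p|_v\asymp(\mathrm Np)^{1/\nu}$ for all $v$. The word *prime* will mean one of these generators.

Put $e(u)=\exp(2\pi i\operatorname{Tr}u)$. The lattices
$$\Lambda_0=\mathcal O^m,\qquad\Lambda_1=(\mathfrak d^{-1})^m$$
are dual under $e(x\cdot\xi)$. For a function $F$ on $\Lambda_i/p\Lambda_i$ and $\xi\in\Lambda_{1-i}$, put
$$\widetilde F(\xi)=(\mathrm Np)^{-m}\sum_{x\in\Lambda_i/p\Lambda_i}F(x)\,e(x\cdot\xi/p).$$
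Call $F$ *homogeneous* if it is real and $F(ax)=F(x)$ for all $a\in(\mathcal O/p)^\times$. Then $F$ is even and $\widetilde F$ is homogeneous.

Fix a Schwartz function $w\ge0$ on $K_\infty^m$ which is a product of radial functions on the spaces $K_v^m$. We require that $w(x)\ge1$ for $\|x\|\le1$ and that the Fourier transform $\widehat w$ has compact support.

**Lemma 3.** *(a) If $F$ is homogeneous modulo $p$ and $\xi\notin p\Lambda_{1-i}$, then*
$$\widetilde F(\xi)=\frac{(\text{mean of }F\text{ on the hyperplane }\xi^\perp)-(\text{mean of }F)}{\mathrm Np-1}.$$
*In particular $|\widetilde F(\xi)|\le4\max|F|/\mathrm Np$.*

*(b) Let $q$ be a product of distinct primes $p$, and let $F_p$ be homogeneous on $\Lambda_i/p\Lambda_i$. There is a constant $c_i=c_i(K,m)$ such that, for $Z>0$,*
$$\sum_{x\in\Lambda_i}w(Z^{-1/\nu}x)\prod_{p\mid q}F_p(x)=c_iZ^m\sum_{\xi\in\Lambda_{1-i}}\widehat w(Z^{1/\nu}\xi/q)\prod_{p\mid q}\widetilde F_p(\xi).$$

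*Proof.* For (a), replace $e(x\cdot\xi/p)$ by its average over the nonzero multiples of $x$. This average is $(\mathrm Np\cdot1_{\xi^\perp}(x)-1)/(\mathrm Np-1)$.

For (b), write $1/q\equiv\sum_p a_p/p\pmod{\mathcal O}$ with $p\nmid a_p$. Poisson summation and the Chinese remainder theorem give the formula with $\widetilde F_p(a_p\xi)$ in place of $\widetilde F_p(\xi)$. These are equal by homogeneity. ∎

## 3. A sieve for cones

Given $A$, let $\mathcal J$ be the set of integers $j$ with
$$\mathcal L^A\le2^j\le B^{1/15}.$$
For $j\in\mathcal J$, let $\mathcal P_j$ be a set of primes with $2^j<\mathrm Np\le2^{j+1}$.

**Proposition 4.** *Let $m\ge3$ and $0<\beta\le1$. There are $A\ge48$, $\gamma$ and $B_0$, depending only on $K,m,\beta$, such that the following holds for $B\ge B_0$.*

*For $p\in\bigcup_j\mathcal P_j$, let $t_p:\Lambda_0/p\Lambda_0\to[-1,1]$ be homogeneous with mean zero. Let $R_p(h)$ be the mean over $x$ of $t_p(x)t_p(x+h)$. Suppose that $E_0\subset\Lambda_0$ and $E_1\subset\Lambda_1$ contain $0$, and that for all $1\le X\le B$ and $j\in\mathcal J$:*

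1. *$\#\{h\in E_0:\|h\|\le X\}\le\mathcal L^2X^{m-1}$ and $\#\{\xi\in E_1:\|\xi\|\le X\}\le\mathcal L^2X$;*
2. *$\sum_{p\in\mathcal P_j}|R_p(h)|\le2^{2j/3}$ for $h\in\Lambda_0\setminus E_0$ with $\|h\|\le B$;*
3. *$\sum_{p\in\mathcal P_j}|\widetilde t_p(\xi)|\le2^{-j/3}$ for $\xi\in\Lambda_1\setminus E_1$ with $\|\xi\|\le B$.*

*Then at most $B^{m-1}\mathcal L^\gamma$ vectors $x\in\Lambda_0$ with $\|x\|\le B$ satisfy*
$$\sum_{p\in\mathcal P_j}t_p(x)\ge\beta\,\frac{2^j}{j}\qquad\text{for all }j\in\mathcal J.\tag{1}$$

*Proof.* We write $U\lesssim U'$ if $U\le\mathcal L^cU'$ for large $B$, where $c$ depends only on $K$ and $m$. The threshold for $B$ may depend on $A$, but **the exponent $c$ does not**. We choose $A$ in Step 4.

### Step 1. The moduli

Put
$$S=\lfloor\log_2B\rfloor,\qquad a=\lceil A\log_2\mathcal L\rceil,\qquad\kappa=\frac1{24m},\qquad u_l=a(1+\kappa)^l.$$
Let $k$ be the largest integer with $(1+2\kappa)u_k\le\kappa S$. Then $1\leq k\ll_m\log\mathcal L$, so $C^k\lesssim1$ for every constant $C=C(K,m)$.

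Let $\mathcal F$ be the family of sets of integers $\{j_0,\dots,j_k\}$ with
$$u_l\le j_l<u_{l+1}\quad(0\le l<k),\qquad j_0+\dots+j_k=S.$$
The partial sums $\sigma_l=j_0+\dots+j_{l-1}$ satisfy
$$(u_l-a)/\kappa\le\sigma_l\le(1+\kappa)u_l/\kappa\qquad(0\leq l\leq k).$$
The choice of $k$ then gives $u_k\le j_k\le4u_k+a/\kappa$. Hence the $j_l$ are strictly increasing, and
$$a\le j_l\le4u_l+24ma\le28ma+\frac{\sigma_l}{6m}\qquad(0\le l\le k).\tag{2}$$
Since $6m\ge18$, every $j_l$ lies in $\mathcal J$ for large $B$. The sum of $1/j$ over the integers in $[u_l,u_{l+1})$ is at least $\kappa/4$, so
$$\sum_{J\in\mathcal F}\prod_{j\in J}\frac1j\ge\frac{(\kappa/4)^k}{S}\gtrsim1.\tag{3}$$

Call $J$ *admissible* if it is a subset of a member of $\mathcal F$. Put $D_J=\prod_{j\in J}2^j$, so that $D_J\le B$. If $J$ is nonempty and $P=2^{\min J}$, then (2) gives
$$\mathcal L^A\le P\le z\,(B/D_J)^{1/(6m)},\qquad z:=2^{28ma}.\tag{4}$$

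Let $\mathcal D_J$ be the set of products $d=\prod_{j\in J}p_j$ with $p_j\in\mathcal P_j$. For such $d$ we have $D_J\le\mathrm Nd\lesssim D_J$ and
$$\log|d|_v=\nu^{-1}\log D_J+O(\log\mathcal L).\tag{5}$$
Distinct products generate distinct ideals, and $D_J$ takes $O(\mathcal L)$ values. Therefore, summing over admissible $J$,
$$\sum_{D_J=D}\#\mathcal D_J\lesssim D,\qquad\sum_J\frac{\#\mathcal D_J}{D_J}\lesssim1.\tag{6}$$

### Step 2. The two sides

Define homogeneous functions $f_p^i$ on $\Lambda_i/p\Lambda_i$ by
$$f_p^0=t_p,\qquad f_p^1=(\mathrm Np)^{m/2}\,\widetilde t_p.$$
Fourier inversion gives $\widetilde{f_p^i}=(\mathrm Np)^{-m/2}f_p^{1-i}$. Since $t_p$ has mean zero, Lemma 3(a) gives $|f_p^1|\le4(\mathrm Np)^{m/2-1}$ everywhere.

Let $\rho_p^i=\widetilde{(f_p^i)^2}$, a function on $\Lambda_{1-i}$. By Parseval, $|\rho^i_p|\le1$. We claim that
$$\sum_{p\in\mathcal P_j}|\rho_p^i(\xi)|\le2^{2j/3}\qquad(\xi\in\Lambda_{1-i}\setminus E_{1-i},\ \|\xi\|\le B).\tag{7}$$
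For $i=1$ this is hypothesis 2, because $\rho_p^1=R_p$. For $i=0$, Lemma 3(a) gives $|\rho_p^0(\xi)|\le4/\mathrm Np$ except at the $O(\mathcal L)$ primes dividing the nonzero vector $\xi$. The sum is then $O(\mathcal L)$, which suffices.

A *sum of level $D$ on side $i$* is a function on $\Lambda_i$ of the form
$$T(x)=\sum_{\substack{J\text{ admissible}\\D_J=D}}b_J\prod_{j\in J}\Big(\sum_{p\in\mathcal P_j}\alpha_pf_p^i(x)\Big),\qquad|b_J|,|\alpha_p|\le1.$$
Here $D\in[1,B]$ is a power of 2 and the coefficients are complex. By (6), $|T|\lesssim D$ on side 0 and $|T|\lesssim D^{m/2}$ on side 1. On either side, hypothesis 1 gives
$$\sum_{x\in E_i,\ \|x\|\le D}|T(x)|^2\lesssim D^{m+1}.\tag{8}$$

Put $\lambda_0=4/3$ and $\lambda_1=m-4/3$. Let $\Delta$ be the least number $\ge1$ such that
$$\sum_{x\in\Lambda_i\setminus E_i,\ \|x\|\le X}|T(x)|^2\le\Delta\,X^mD\,(D/X)^{\lambda_i}(B/D)^{1/6}\tag{9}$$
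for both $i$, all $D$, all $0<X\le D$, and all sums $T$ of level $D$ on side $i$. This number is finite: for fixed $B$ the left side is bounded, and it vanishes for small $X$. We shall bound $\Delta$ by a power of $\mathcal L$.

### Step 3. Poisson summation

We claim that for $X\ge D$, every sum $T$ of level $D$ on side $i$ satisfies
$$\sum_{x\in\Lambda_i,\ \|x\|\le X}|T(x)|^2\lesssim X^mD\Big(1+\Delta\,(D/X)^{\lambda_i}(B/D)^{1/6}\Big).\tag{10}$$

Extend $f^i_p$, $\rho^i_p$ and $\alpha_p$ multiplicatively in the subscript. Let $Z=\mathcal L^{c'}X$, where $c'=c'(K,m)\geq0$ is chosen below. The left side of (10) is at most $\sum_xw(Z^{-1/\nu}x)|T(x)|^2$.

Expand the square as a sum over $d\in\mathcal D_J$ and $d'\in\mathcal D_{J'}$. Write $d=gd_1$ and $d'=gd_2$, where $g$ is the product of the common primes. Then $g\in\mathcal D_I$ for some $I\subset J\cap J'$. Fix $I$, and put
$$D'=D/D_I,\qquad X'=DD'/X\le D'.$$
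The remaining variables are $J,J'\supset I$, an arbitrary $g\in\mathcal D_I$, and coprime $d_1\in\mathcal D_{J\setminus I}$, $d_2\in\mathcal D_{J'\setminus I}$. Coprimality of $g$ with $d_1d_2$ is automatic. The coefficient of such a term is $b_J\overline{b_{J'}}|\alpha_g|^2\alpha_{d_1}\overline{\alpha_{d_2}}$. By Lemma 3(b), its sum over $x$ equals
$$c_iZ^m\sum_{\xi\in\Lambda_{1-i}}\widehat w\Big(\frac{Z^{1/\nu}\xi}{gd_1d_2}\Big)\,\rho_g^i(\xi)\,\frac{f_{d_1}^{1-i}(\xi)\,f_{d_2}^{1-i}(\xi)}{\mathrm N(d_1d_2)^{m/2}}.$$
We now separate $g$, $d_1$ and $d_2$.

*The weight.* By (5), the vector
$$u=\big(\log|gd_1d_2|_v-\nu^{-1}\log(DD')\big)_v\in\mathbb R^r$$
lies in a cube of side $O(\log\mathcal L)$ centred at $0$. Let $\chi$ be a smooth function equal to 1 on this cube, supported within distance 1 of it, and with bounded derivatives. Since $\widehat w$ is radial at each place, the weight equals
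$$\Phi_\xi(u)=\chi(u)\,\widehat w\Big(\big((Z/(DD'))^{1/\nu}\exp(-u_v)\,\xi_v\big)_v\Big).$$
The function $\Phi_\xi$ vanishes identically unless $\|\xi\|\lesssim DD'/Z$. Choose $c'$ so that this forces $\|\xi\|\le X'$.

Since $\widehat w$ is smooth with compact support, the derivatives of $\Phi_\xi$ are bounded uniformly in all parameters. Hence
$$\Phi_\xi(u)=\int_{\mathbb R^r}\Psi_\xi(\tau)\exp(\sqrt{-1}\,\tau\cdot u)\,d\tau,\qquad|\Psi_\xi(\tau)|\lesssim(1+|\tau|)^{-r-1}.$$
For fixed $\tau$, the exponential is a constant times a product of factors indexed by the primes dividing $gd_1d_2$. All these have modulus 1.

*Coprimality.* Let $\epsilon_p$ be independent uniform random signs. Then
$$1_{(d_1,d_2)=1}=\mathbb E\prod_{p\mid d_1}(1+\epsilon_p)\prod_{p\mid d_2}(1-\epsilon_p).$$

*The norms.* If $d_1=\prod p_j$, then $(\mathrm Nd_1)^{-m/2}=D'^{-m/2}\prod(2^j/\mathrm Np_j)^{m/2}$. The same holds for $d_2$.

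Fix $\tau$ and the signs, and absorb the factors attached to individual primes into the $\alpha_p$. Up to factors of size at most $2^{k+1}$, the sums over $(J,d_1)$ and $(J',d_2)$ become $D'^{-m/2}T_1(\xi)$ and $D'^{-m/2}T_2(\xi)$. Here $T_1,T_2$ are sums of level $D'$ on side $1-i$ **whose coefficients depend on neither $g$ nor $\xi$**. Since $2|T_1T_2|\le|T_1|^2+|T_2|^2$, the total contribution of $I$ has absolute value
$$\lesssim(X/D')^m\sup_{T'}\sum_{\|\xi\|\le X'}\Big(\sum_{g\in\mathcal D_I}|\rho_g^i(\xi)|\Big)|T'(\xi)|^2,$$
where $T'$ runs over sums of level $D'$ on side $1-i$.

For $\xi\in E_{1-i}$ we use $|\rho_g^i|\le1$ and (8). These $\xi$ contribute
$$\lesssim X^mD\cdot\#\mathcal D_I/D_I.$$
For $\xi\notin E_{1-i}$, the sum over $g$ factors and is at most $D_I^{2/3}$ by (7). Apply (9) with $X'$ and $D'$. Since $X'/D'=D/X$ and $\lambda_0+\lambda_1=m$, these $\xi$ contribute
$$\lesssim\Delta\,X^mD\,(D/X)^{\lambda_i}(B/D)^{1/6}\,D_I^{-1/6}.$$
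Now sum over $I$, using (6) and $\sum_ID_I^{-1/6}\le\prod_{j\ge1}(1+2^{-j/6})\ll1$. This proves (10).

Together, (9) and (10) show that the bound (10) holds for **every** $X>0$ when the sum is restricted to $x\notin E_i$.

### Step 4. Deleting the smallest prime

Let $T$ be a sum of level $D$ on side $i$, and let $X\le D$. If $D=1$ then $|T|\le1$, and (9) holds with $O(1)$ in place of $\Delta$.

Suppose $D>1$. Grouping the sets $J$ by their least element gives
$$T=\sum_jF_jT_j,\qquad F_j=\sum_{p\in\mathcal P_j}\alpha_pf_p^i.$$
There are $O(\mathcal L)$ terms. In each of them $P=2^j$ satisfies (4) with $D_J=D$, and $T_j$ is a sum of level $D/P$ on side $i$.

For $x\notin E_i$ with $\|x\|\le X$ we have
$$|F_j(x)|^2\ll P^{\lambda_i+2/3}.$$
On side 0 this is the trivial bound $P^2$. On side 1 it is the bound $P^{m-2/3}$ from hypothesis 3. Apply the last sentence of Step 3 to $T_j$:
$$\begin{aligned}\sum_{x\notin E_i,\ \|x\|\le X}|T(x)|^2&\lesssim\max_P\,P^{\lambda_i+2/3}X^m\frac DP\Big(1+\Delta\Big(\frac D{PX}\Big)^{\lambda_i}\Big(\frac{BP}D\Big)^{1/6}\Big)\\&=X^mD\,\max_P\Big(P^{\lambda_i-1/3}+\Delta P^{-1/6}(D/X)^{\lambda_i}(B/D)^{1/6}\Big).\end{aligned}$$
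By (4) we have $P^{\lambda_i-1/3}\le P^m\le z^m(B/D)^{1/6}$ and $P^{-1/6}\le\mathcal L^{-A/6}$. Also $D/X\ge1$. The minimality of $\Delta$ therefore gives
$$\Delta\le\mathcal L^c\big(z^m+\Delta\mathcal L^{-A/6}\big),\qquad c=c(K,m).$$
Choose $A=\max(48,6c+6)$. Since $\Delta$ is finite, for large $B$ we obtain $\Delta\le2\mathcal L^cz^m\le\mathcal L^{O_{K,m}(1)}$.

### Step 5. Conclusion

Take
$$T(x)=\sum_{J\in\mathcal F}\prod_{j\in J}\sum_{p\in\mathcal P_j}t_p(x),$$
a sum of level $2^S\in(B/2,B]$ on side 0. By (10), $\sum_{\|x\|\le B}|T(x)|^2\lesssim\Delta B^{m+1}$. If $x$ satisfies (1), then (3) gives $T(x)\gtrsim\beta^{k+1}B$. The number of such $x$ is thus $\lesssim\Delta\beta^{-2k-2}B^{m-1}$. Since $k\ll_m\log\mathcal L$, the proposition follows. ∎

## 4. A bound in two variables

Functions that factor through a fixed linear map $K^m\to K^2$ need not satisfy the hypotheses of Proposition 4. For them a weaker saving will suffice, provided its exponent exceeds $1/2$.

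**Lemma 5.** *Let $A\ge48$ and $0<\eta<1$, and let $B$ be large in terms of $K$ and $\eta$. Let $j\in\mathcal J$ and suppose $\#\mathcal P_j\ge\eta2^j/j$. For $p\in\mathcal P_j$, let $\psi_p:(\mathcal O/p)^2\to[-1,1]$ be homogeneous with mean zero. Then at most $B^{2-11/20}$ vectors $y\in\mathcal O^2$ with $\|y\|\le B/\eta$ satisfy*
$$\Big|\sum_{p\in\mathcal P_j}\psi_p(y)\Big|\ge\eta\,\#\mathcal P_j.$$

*Proof.* Put $P=2^j$, $M=\#\mathcal P_j$ and $Z=B/\eta$. Let $k$ be the largest integer with $P^k\le B^{2/3}$. Then $k\le\mathcal L$, and $P^k\ge B^{3/5}$ because $P\le B^{1/15}$. The letter $C$ denotes varying constants depending on $K$ and $\eta$.

Expand
$$\sum_yw(Z^{-1/\nu}y)\Big(\sum_p\psi_p(y)\Big)^{2k}$$
as a sum over $2k$-tuples of primes. Given a tuple, let $q$ be the product of its distinct primes. Apply Lemma 3(b) with $m=2$, taking $F_p$ to be the appropriate power of $\psi_p$.

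The term $\xi=0$ is $O(Z^2)$. It vanishes unless each prime in the tuple occurs at least twice, and there are at most $M^kk^{2k}$ such tuples.

For $\xi\ne0$, let $g$ be the product of the primes $p\mid q$ with $\xi\in p\Lambda_1$. By Lemma 3(a), the product of Fourier coefficients has absolute value at most $C^k/\mathrm N(q/g)$. On the support of the weight, $\xi/g$ is a nonzero vector of $\Lambda_1$ with $\|\xi/g\|\le C^k\mathrm N(q/g)/Z$. By (F1) there are at most $C^k\mathrm N(q/g)^2/Z^2$ such vectors. There are at most $4^k$ choices of $g$. So for each tuple the nonzero frequencies contribute at most
$$C^k\mathrm Nq\le C^kP^{2k}\le C^kB^2P^{-k}.$$

Divide the resulting moment bound by $(\eta M)^{2k}$. The number of $y$ in question is at most
$$C^kB^2\big((k^2/M)^k+P^{-k}\big)\le B^2(\mathcal L^4/P)^k\le B^2P^{-11k/12}\le B^{2-11/20}.\qquad∎$$

## 5. Proof of Theorem 1

Put $m=n+1$. Implied constants may now depend on $f$, and $B$ is large in terms of $f$. By (F2) it suffices to bound the size of
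$$\mathcal A(B)=\{x\in\mathcal O^m\setminus\{0\}:\|x\|\le B,\ [x]\in f(V(K))\}.$$

### Step 1. Reductions

By (F1) we may replace $V$ by a dense open subset. We may assume that $V$ is geometrically integral, since otherwise its smooth locus has no $K$-points. We use induction on $n$. The case $n=1$ of the theorem follows from (F3), so let $n\ge2$.

Suppose that, for some $Q\in\mathbb P^n(K)$, the preimage in $V$ of the generic line through $Q$ is not geometrically irreducible. Take coordinates with $Q=(0:\dots:0:1)$ and project from $Q$. Then $K(\mathbb P^{n-1})$ is not algebraically closed in $K(V)$, and its algebraic closure there has degree between 2 and $\delta$.

After shrinking $V$, the map $V\to\mathbb P^{n-1}$ therefore factors through a cover of $\mathbb P^{n-1}$ of that degree. By induction and (F2), the vector $(x_0,\dots,x_{n-1})$ takes $\ll B^{n-1}\mathcal L^{O_{K,n,\delta}(1)}$ values on $\mathcal A(B)$. There are $O(B)$ values of $x_n$, so the theorem holds in this case. We may thus assume:

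$(*)$ *For every $Q\in\mathbb P^n(K)$, the generic line through $Q$ has geometrically irreducible preimage in $V$.*

Shrink $V$ so that it is finite étale over $U=\{G\ne0\}$, where $G$ is a nonconstant form over $\mathcal O$. Let $Y\to U_{\overline K}$ be the Galois closure of $V_{\overline K}\to U_{\overline K}$. Its group $\Gamma\subset S_\delta$ is transitive. Let $\theta$ be the proportion of elements of $\Gamma$ having a fixed point. By Jordan's theorem, $\theta\le1-1/\delta!$.

### Step 2. The local functions

Let $K'$ be the compositum of the Hilbert class field of $K$ with the constant field of the Galois closure of $K(V)/K(\mathbb P^n)$. Then $K'/K$ is Galois, of degree bounded in terms of $K$ and $\delta$. The variety $Y$, its $\Gamma$-action and its map to $V$ are defined over $K'$.

Prime ideals that split completely in $K'$ are principal. Let $\mathcal P_j$ consist of all the corresponding primes with $2^j<\mathrm Np\le2^{j+1}$. By Chebotarev's density theorem, for large $j$,
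$$\#\mathcal P_j\ge\frac{2^j}{[K':K]\,j}.\tag{11}$$

Spread out the covers after inverting a suitable integer. Our primes have norm greater than $\mathcal L^{48}$, so they avoid any fixed finite set. For each $p$ choose a prime ideal of $K'$ above it; its residue field is $\mathcal O/p$. We identify both $\Lambda_i/p\Lambda_i$ with $(\mathcal O/p)^m$. Put
$$\Omega_p=\{x\in(\mathcal O/p)^m:G(x)\ne0,\ [x]\in f(V(\mathcal O/p))\},\qquad\varphi_p=1_{\Omega_p}-\frac{\#\Omega_p}{(\mathrm Np)^m}.$$
The function $\varphi_p$ is homogeneous, has mean zero, and satisfies $|\varphi_p|\le1$. A vector with $G(x)\ne0$ lies in $\Omega_p$ exactly when its Frobenius class has a fixed point. By (F5), $\Omega_p$ has density $\theta+O((\mathrm Np)^{-1/2})$.

Let $x\in\mathcal A(B)$. Then $G(x)$ is nonzero and has $O(\mathcal L)$ prime factors. If $p\nmid G(x)$, a rational point above $[x]$ is $p$-integral because the cover is finite. So $x\bmod p\in\Omega_p$. It follows that
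$$\sum_{p\in\mathcal P_j}\varphi_p(x)\ge\frac{\#\mathcal P_j}{2\,\delta!}\qquad(x\in\mathcal A(B),\ j\in\mathcal J).\tag{12}$$

### Step 3. Two cancellation estimates

Let $\mathcal C$ be the closure, in the dual projective space, of the set of hyperplanes whose preimage in $Y$ is not geometrically irreducible. By (F4), $\dim\mathcal C\le1$. The Galois closure is unique up to isomorphism, so $\mathcal C$ is defined over $K$. Fix forms of positive degree over $\mathcal O$ that define it.

Suppose one of these forms is nonzero at $\xi$ modulo $p$. By constructibility, for large $p$ the hyperplane $\xi^\perp$ then has geometrically irreducible preimage in the reduction of $Y$. By (F5), $\Omega_p$ has density $\theta+O((\mathrm Np)^{-1/2})$ on this hyperplane. For such $\xi$, Lemma 3(a) gives
$$\widetilde\varphi_p(\xi)\ll(\mathrm Np)^{-3/2}.\tag{13}$$

We also claim that
$$(\mathrm Np)^{-m}\sum_{x\bmod p}\varphi_p(x)\varphi_p(x+h)\ll(\mathrm Np)^{-1/2}\qquad\text{if }p\nmid G(h).\tag{14}$$
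Pull $Y$ back to $\{G\ne0\}\subset\mathbb A^m$. The result is a geometrically irreducible $\Gamma$-cover, since it is a $\mathbb G_m$-bundle over $Y$. Let $h\in\overline K^m$ with $G(h)\ne0$. Every component of $\{G(x)=0\}$ contains the origin, whereas $\{G(x+h)=0\}$ does not. So these two hypersurfaces have no common component.

The intersection of the function fields of the cover and of its translate by $h$ is therefore unramified at every prime divisor of $\mathbb A^m_{\overline K}$. By purity of the branch locus and the simple connectedness of affine space in characteristic zero, this intersection is $\overline K(\mathbb A^m)$. Both extensions are Galois, so their fibre product is a geometrically irreducible $(\Gamma\times\Gamma)$-cover.

These fibre products form a family parametrized by $\{h:G(h)\ne0\}$. The locus where geometric irreducibility fails is constructible and has no point of characteristic zero. Hence it lies over finitely many primes. At the other primes, (F5) shows that $\Omega_p\cap(\Omega_p-h)$ has density $\theta^2+O((\mathrm Np)^{-1/2})$. This proves (14).

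### Step 4. Removing rational pencils

Let $W_1,\dots,W_s\subset K^m$ be the two-dimensional subspaces corresponding to the $K$-rational lines in $\mathcal C$. Possibly $s=0$.

We first bound $s$ in terms of $\delta$. Each such line is a component of $\mathcal C$, so it is a pencil of hyperplanes whose generic member has geometrically reducible preimage in $Y$. The algebraic closure in $\overline K(Y)$ of the function field of the pencil is then a proper extension of $\overline K(\mathbb P^1)$. It ramifies over at least two points. Its compositum with $\overline K(\mathbb P^n)$ is branched exactly along the corresponding hyperplanes, and these determine the pencil. Distinct pencils thus give distinct subgroups of $\Gamma$, so $s\le2^{\delta!}$.

Choose a basis $a_l,b_l\in\mathcal O^m$ of $W_l$ and put $\pi_l(x)=(a_l\cdot x,\ b_l\cdot x)$. For large $p$ this map is surjective modulo $p$. Let $\overline W_l$ be the span of $a_l,b_l$ modulo $p$.

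Let $\Pi_l$ be the operator that averages a function on $(\mathcal O/p)^m$ over the fibres of $\pi_l$. It preserves homogeneity and the mean, and it does not increase the maximum norm. It multiplies Fourier coefficients by $1_{\overline W_l}$. Define
$$t_p=2^{-s}(1-\Pi_1)\cdots(1-\Pi_s)\varphi_p.$$
Then $t_p$ is homogeneous with mean zero, $|t_p|\le1$, and
$$\widetilde t_p=0\ \text{ on }\bigcup_l\overline W_l,\qquad\widetilde t_p=2^{-s}\widetilde\varphi_p\ \text{ elsewhere}.\tag{15}$$
Telescoping the product gives
$$t_p=2^{-s}\varphi_p-\sum_{l=1}^s\psi_{l,p}\circ\pi_l,\qquad\text{where }\ \psi_{l,p}\circ\pi_l=2^{-s}\,\Pi_l\prod_{l'<l}(1-\Pi_{l'})\varphi_p.\tag{16}$$
Each $\psi_{l,p}:(\mathcal O/p)^2\to[-1,1]$ is homogeneous with mean zero.

### Step 5. The hypotheses of Proposition 4

Write $P=2^j$ with $j\in\mathcal J$, so that $P\geq\mathcal L^{48}$.

*The set $E_1$.* Let $E_1$ consist of $0$ and all $\xi\in\Lambda_1\setminus\bigcup_lW_l$ with $[\xi]\in\mathcal C(K)$. A geometric component of $\mathcal C$ which is a point, or is not defined over $K$, has finitely many $K$-points. Apart from the rational lines, the other components are curves of degree at least 2. By (F3) and (F2), $E_1$ has $O(X\log2X)$ elements with $\|\xi\|\le X$.

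Let $\xi\notin E_1$ with $\|\xi\|\le B$. If $\xi$ lies in some $W_l$, then $\widetilde t_p(\xi)=0$ for all our primes, by (15). Otherwise some defining form of $\mathcal C$ is nonzero at $\xi$, and it remains nonzero modulo all but $O(\mathcal L)$ primes. Use Lemma 3(a) at those $O(\mathcal L)$ primes, and (13) and (15) at the rest. This gives
$$\sum_{p\in\mathcal P_j}|\widetilde t_p(\xi)|\ll P^{-1/2}+\mathcal L/P.$$

*The set $E_0$.* Let $E_0$ be the zero set in $\Lambda_0$ of $G_1(h)=G(h)\prod_l(a_l\cdot h)$. By (F1) it has $O(X^{m-1})$ elements with $\|h\|\le X$.

Suppose $p\nmid G_1(h)$. By (15), $4^sR_p(h)$ is the left side of (14) minus
$$\sum_{\xi\in\bigcup_l\overline W_l}\widetilde\varphi_p(\xi)^2\,e(h\cdot\xi/p).\tag{17}$$
The term $\xi=0$ vanishes. The range of summation is a union of at most $s(\mathrm Np+1)$ one-dimensional subspaces, and at most $s$ of them are orthogonal to $h$. On the nonzero vectors of each subspace, $\widetilde\varphi_p^{\,2}$ is a constant of size $O((\mathrm Np)^{-2})$. The character sums over these vectors to $\mathrm Np-1$ if the subspace is orthogonal to $h$, and to $-1$ otherwise.

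So (17) is $O(1/\mathrm Np)$, and $R_p(h)\ll(\mathrm Np)^{-1/2}$. If $h\notin E_0$ and $\|h\|\le B$, only $O(\mathcal L)$ primes divide $G_1(h)$. Hence
$$\sum_{p\in\mathcal P_j}|R_p(h)|\ll P^{1/2}+\mathcal L.$$

All three hypotheses of Proposition 4 therefore hold once $B$ is large.

### Step 6. Counting

Fix a small $\eta>0$, depending on $f$, with the following properties: $s\eta\le2^{-s}/(4\,\delta!)$; $\eta\le1/[K':K]$; and $\|\pi_l(x)\|\le\|x\|/\eta$ for all $l$ and $x$. Call $x\in\mathcal A(B)$ *exceptional* if, for some $l$ and some $j\in\mathcal J$,
$$\Big|\sum_{p\in\mathcal P_j}\psi_{l,p}(\pi_l(x))\Big|\ge\eta\,\#\mathcal P_j.$$

If $x$ is not exceptional, then (11), (12) and (16) give
$$\sum_{p\in\mathcal P_j}t_p(x)\ge\frac{2^{-s}\,\#\mathcal P_j}{4\,\delta!}\ge\beta\,\frac{2^j}j\qquad(j\in\mathcal J),$$
where $\beta>0$ can be taken to depend only on $K$ and $\delta$. Take $A$ from Proposition 4 for this $\beta$. The proposition shows that there are at most $B^n\mathcal L^\gamma$ such $x$, with $\gamma=\gamma(K,n,\delta)$.

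It remains to count the $x$ that are exceptional for a given $l$. Extend $\pi_l=(y_0,y_1)$ to independent linear forms $y_0,\dots,y_n$ with coefficients in $\mathcal O$. By Lemma 5, summed over $j$, the pair $(y_0,y_1)$ takes $O(\mathcal LB^{2-11/20})$ values. Since $n\ge2$, the vector $y'=(y_0,\dots,y_{n-1})$ takes $O(\mathcal LB^{n-11/20})$ values.

The pullback of $V$ to the affine cone is birational, over $\mathbb A^m$, to a hypersurface $F(y',y_n,z)=0$. Here $F$ has coefficients in $K$ and is monic of degree $\delta$ in $z$. For $x\in\mathcal A(B)$ outside a fixed hypersurface, $F(y',y_n,z)$ has a root $z\in K$.

Apply $(*)$ to the point $Q=\{y'=0\}$. It shows that $F$ is absolutely irreducible as a polynomial in $(y_n,z)$ over $K(y')$. By the Bertini–Noether theorem, it remains so at every $y'$ outside a fixed hypersurface. The two excluded hypersurfaces account for $O(B^n)$ vectors $x$, by (F1).

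For each remaining $y'$, the specialized polynomial has height $B^{O(1)}$. By (F6) there are $O(\mathcal L^6B^{1/2})$ possible values of $y_n$. The number of exceptional $x$ is therefore
$$\ll B^n+\mathcal L^7B^{n-11/20+1/2}\ll B^n.$$

Thus $\#\mathcal A(B)\ll_fB^n\mathcal L^\gamma$, which proves Theorem 1. ∎
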